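\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}

\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\F{\mathbf F}
\def\Cp{\mathbf C_p}
\def\PP{\mathbf P}
\def\EE{\mathbf E}
\def\cL{\mathcal L}
\def\cH{\mathcal H}
\def\cT{\mathcal T}
\def\cF{\mathcal F}
\def\cO{\mathcal O}
\def\PGL{\operatorname{PGL}}
\def\res{\operatorname{res}}
\def\ord{\operatorname{ord}}
\def\dist{\operatorname{dist}}
\def\codim{\operatorname{codim}}
\def\ev{\operatorname{ev}}
\def\col{\kappa^{\mathrm{col}}}
\def\sch{\kappa^{\mathrm{sch}}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Nonvanishing of $\cL$-invariants]{Nonvanishing of $\cL$-invariants for a positive proportion of newforms}
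\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, for every prime $p$ and every even weight, that a positive proportion of the newforms of large squarefree level with an exceptional zero at $p$ have nonzero $\cL$-invariant. In weight two the proportion is at least an absolute constant times $p^{-1/2}$. The same bounds hold, uniformly, when zero is replaced by any other value. The proof exhibits a large nondegenerate block in the period pairing of a Mumford curve, between two families of cycles on which the monodromy pairing vanishes.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $p$ be a prime, let $N$ be prime to $p$, and let $f$ be a newform of even weight $k$ on $\Gamma_0(pN)$ with $a_p(f) = p^{k/2-1}$. Mazur, Tate, and Teitelbaum \cite{MTT} observed that the $p$-adic $L$-function of $f$ vanishes at the central point, whether or not the complex $L$-function does. They predicted that its derivative is the algebraic part of the central value, multiplied by a local invariant $\cL_f \in \Cp$:
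\begin{equation} \label{eqn:ez}
L_p'(f,k/2) = \cL_f \cdot L^{\rm alg}(f,k/2).
\end{equation}
This formula is now a theorem; see \cite{GS} for weight two and \cite{Colmez05} for a survey of the general case. It detects the complex central value only if $\cL_f \neq 0$, and it is conjectured that $\cL_f$ never vanishes (see \cite{Greenberg} and \cite[\S2.8]{SZ}).

When $f$ comes from an elliptic curve over $\Q$ with Tate parameter $q$, we have $\cL_f = \log q / \ord q$. The conjecture then follows from the transcendence of $q$, proved by Barr\'e-Sirieix, Diaz, Gramain, and Philibert \cite{BDGP}. No such argument is available for a general newform, even in weight two.

We will prove the conjecture for a positive proportion of the newforms of any fixed weight. Write $\cF_k(p,N)$ for the set of newforms as above, and let $N$ run through the squarefree integers prime to $p$. Set
\begin{equation} \label{eqn:delta}
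\delta(p,k) = \liminf_{N \to \infty} \ \inf_{c \in \Cp} \frac{\#\{ f \in \cF_k(p,N) : \cL_f \neq c \}}{\# \cF_k(p,N)}.
\end{equation}
Our main result, Theorem~\ref{thm:main}, asserts that for all primes $p$ and all even $k \geq 2$,
\begin{equation} \label{eqn:main}
\delta(p,k) > 0 \qquad \text{and} \qquad \delta(p,2) \geq \frac{\frac{4}{\pi}\sqrt p - 10}{p+1}.
\end{equation}
There is no hypothesis on coefficient fields or on residual representations. We do not prove the conjecture for every newform, nor for a set of density one.

The argument is easiest to describe in weight two. The forms in $\cF_2(p,N)$ appear in the Jacobian of a Shimura curve that is totally degenerate at $p$. If $G$ is the dual graph, this Jacobian is the quotient of a torus by a lattice, described by a pairing
\begin{equation*}
q : H_1(G,\Z) \times H_1(G,\Z) \to \Cp^\times .
\end{equation*}
Its valuation $\ord q$ is the monodromy pairing, which measures the edges shared by two cycles. The $\cL$-invariants are the eigenvalues of $\log q$ with respect to $\ord q$, so we must bound the rank of $\log q - c \ord q$ from below.

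On a pair of disjoint cycles the monodromy pairing vanishes, and $c$ disappears from the problem. The period is then a unit close to $1$, and the leading term of its logarithm is determined by the places where the two cycles come closest together. We construct two sparse subgraphs of $G$ that approach each other only at prescribed places. Each place contributes one to the rank, apart from a loss that can be made small in comparison, and the number of places is proportional to the genus.

Section~\ref{sec:forms} contains the analytic estimates, in any weight, and Section~\ref{sec:periods} recalls the definition of the periods. The rank bound is proved in Section~\ref{sec:rank}. It applies to every cocompact lattice in $\PGL_2(\Q_p)$ whose quotient graph has few short cycles. In Section~\ref{sec:two} we compute the leading term in weight two for an arbitrary pair of disjoint subgraphs, which gives the explicit constant in~\eqref{eqn:main}. We return to newforms in Section~\ref{sec:newforms}. The subgraphs are constructed in Appendix~\ref{sec:random}.

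The theorem of \cite{BDGP} implies that each Galois orbit in $\cF_2(p,N)$ contains a form with $\cL_f \neq 0$, since otherwise the associated abelian variety would be isogenous to a power of the Tate curve with parameter $p$. This does not give a positive proportion, because most newforms lie in large orbits \cite{Serre}. For an individual form, nonvanishing can be checked by computation \cite{Graf,BP}, and it can sometimes be read off from the Galois representation modulo $p$ \cite{BM}. The closest statistical results concern fixed level and weight tending to infinity. There Bergdall and Pollack \cite{BP} have conjectured a distribution for the valuations of $\cL$-invariants. An \cite{An} has proved it, apart from the separation by the sign of $a_p$, for the residual representations to which the ghost conjecture is known to apply. These results give no information in a fixed weight, and we know of no earlier positive proportion in weight two.

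Several ingredients come from elsewhere. We use Teitelbaum's construction of the $\cL$-invariant \cite{Teitelbaum}, and Lemmas~\ref{lem:norm} and~\ref{lem:decay} are versions of the estimates of Amice--V\'elu and Vishik that underlie it (see \cite{DT}). In weight two, the dependence of periods on the distance between cycles is visible in the product formula of Manin and Drinfeld \cite{MD}, and Proposition~\ref{prop:leading} is an analogue of Fay's expansion of the period matrix of a degenerating Riemann surface \cite{Fay}. Routing paths through a sparse set of vertices is a familiar device in the theory of cost \cite{Gaboriau}. The partition in Lemma~\ref{lem:partition} is the one obtained from Gaussian waves on a tree, as in \cite{CGHV,Lyons}.

\subsection*{Conventions}

We fix an embedding $\overline{\Q} \subset \Cp$, so that Galois conjugate newforms are counted separately. The absolute value and the logarithm satisfy $|p| = p^{-1}$ and $\log p = 0$. By $\cL_f$ we mean the invariant of Fontaine and Mazur \cite{Mazur}, which in weight two is that of \cite{MTT}. Its sign varies in the literature, but this does not affect~\eqref{eqn:delta}. The weight $k \geq 2$ is always even. Paths in a tree do not backtrack, and a \emph{line} is a path that is infinite in both directions.

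\section{Forms on the $p$-adic half plane}
\label{sec:forms}

Let $\cH$ be the rigid analytic space $\PP^1 - \PP^1(\Q_p)$ over $\Cp$, and let $\cT$ be the Bruhat--Tits tree of $\PGL_2(\Q_p)$. We refer to \cite{DT} for the basic facts about the reduction map $\cH \to \cT$. The preimage of a vertex $v$ is an affinoid $\cH_v$. Its reduction is the complement of the $\F_p$-points in a projective line $\PP^1_v$. These points correspond to the oriented edges $e$ leaving $v$, and we denote them by $t_e$.

A \emph{coordinate} is a function of degree one on $\PP^1$ that is defined over $\Q_p$. It identifies the vertices of $\cT$ with the discs $a + p^j \Z_p$ in $\Q_p$. We call $z$ a \emph{coordinate at $v$} if $v$ corresponds to $\Z_p$. It is \emph{adapted} to the oriented edge $e = (v,w)$ if, in addition, $w$ corresponds to $p\Z_p$. In that case the preimage of the open edge is the annulus $|p| < |z| < 1$. The disc $U_e = \{ |z| < 1\}$ contains all points lying over vertices on the same side of $e$ as $w$.

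By a \emph{form} we will mean an expression $\omega = \phi(z)\,dz^{k/2}$ with $\phi$ rigid analytic on $\cH$. Let $V$ be the space of global sections of $(\Omega^1_{\PP^1})^{\otimes (1-k/2)}$. It has dimension $k-1$, and its elements are $P = \psi(z)\,dz^{1-k/2}$ with $\psi$ a polynomial of degree at most $k-2$. The product $P\omega$ is a $1$-form on $\cH$.

If $z$ is a coordinate at $v$, we write $\|\omega\|_v$ and $\|P\|_v$ for the suprema of $|\phi|$ and $|\psi|$ on $\cH_v$. They do not depend on $z$. We put $\|\omega\| = \sup_v \|\omega\|_v$ and call $\omega$ \emph{bounded} if this is finite. Suppose that $z$ is adapted to $e = (v,w)$ and that
\begin{equation} \label{eqn:laurent}
\omega = \sum_{j \in \Z} a_j z^j \, dz^{k/2}
\end{equation}
on the annulus of $e$. Since $z/p$ is a coordinate at $w$, Cauchy's inequalities give
\begin{equation} \label{eqn:cauchy}
|a_j| \leq \|\omega\|_v \qquad \text{and} \qquad |a_j|\,|p|^{j+k/2} \leq \|\omega\|_w .
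\end{equation}
If $\|\omega\|_v \leq 1$, then $\omega$ reduces to a rational section of $(\Omega^1)^{\otimes k/2}$ on $\PP^1_v$ that is regular away from the $\F_p$-points. Its expansion at $t_e$ is the reduction of~\eqref{eqn:laurent}.

A \emph{cochain} is a function $\alpha$ from the oriented edges of $\cT$ to the dual space $V^\vee$ that changes sign when $e$ is replaced by the opposite edge $\bar e$. It is \emph{harmonic at $v$} if its values on the edges leaving $v$ sum to zero, and \emph{harmonic} if this holds at every vertex. Its norm $\|\alpha\|$ is the supremum of $|\alpha(e)(P)|$ over all $e = (v,w)$ and all $P$ with $\|P\|_v \leq 1$. All of these norms are compatible with the action of $\PGL_2(\Q_p)$.

A form $\omega$ determines a cochain $\res \omega$, where $(\res\omega)(e)(P)$ is the coefficient of $dz/z$ in $P\omega$ for a coordinate adapted to $e$. This cochain is harmonic by the residue theorem.

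\begin{lemma} \label{lem:norm}
If $\omega$ is bounded then $\|\omega\| \leq \|\res \omega\|$.
\end{lemma}
\begin{proof}
It is enough to show that $\|\omega\|_v \leq \max \bigl( \|\res\omega\|,\ |p|^{k/2} \|\omega\| \bigr)$ for each $v$. Suppose that this fails, and scale $\omega$ so that $\|\omega\|_v = 1$. Consider the expansion~\eqref{eqn:laurent} on an edge $e$ leaving $v$. For $1-k \leq j \leq -1$ we have $a_j = (\res\omega)(e)(z^{-1-j}dz^{1-k/2})$, so $|a_j| < 1$. For $j \leq -k$ we have $|a_j| \leq |p|^{k/2} \|\omega\| < 1$ by~\eqref{eqn:cauchy}. The reduction of $\omega$ is therefore a nonzero global section of $(\Omega^1)^{\otimes k/2}$ on a projective line, which is impossible.
\end{proof}

Let $S$ be a finite subtree of $\cT$, and let $\partial S$ be the set of oriented edges $(v,w)$ with $v \notin S$ and $w \in S$. Then $Y_S = \bigcap_{e \in \partial S} U_e$ is the preimage in $\cH$ of the union of $S$ and the open edges in $\partial S$.

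\begin{lemma} \label{lem:ML}
Suppose that $\res\omega$ vanishes on $\partial S$. For each $e \in \partial S$, choose an adapted coordinate and let $\omega_e$ be the sum of the terms with $j \geq 0$ in~\eqref{eqn:laurent}. Then $\omega_e$ is holomorphic on $U_e$, and $\omega = \sum_{e \in \partial S} \omega_e$ on $Y_S$.
\end{lemma}
\begin{proof}
The first assertion is clear. On the annulus of $e$, the difference $\omega - \omega_e$ involves only the terms with $j \leq -k$. It therefore extends holomorphically to the disc $|z| > |p|$, including the point $z = \infty$. This disc is contained in $U_{e'}$ for every other $e' \in \partial S$. Thus $\omega - \sum \omega_e$ extends from $Y_S$ to a global section of $(\Omega^1)^{\otimes k/2}$ on $\PP^1$, and must vanish.
\end{proof}

We write $\int_x^y \eta$ for the Coleman integral \cite{Coleman} of an analytic $1$-form on $\cH$. It is linear in $\eta$, additive in the endpoints, and invariant under $\PGL_2(\Q_p)$. If $\eta = dh$ for an analytic function $h$ on some $Y_S$ containing $x$ and $y$, then the integral is $h(y) - h(x)$. In the situation of Lemma~\ref{lem:ML}, we may therefore integrate $P\omega$ between points of $Y_S$ by integrating each power series $P\omega_e$ term by term.

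\begin{lemma} \label{lem:decay}
Let $\tau$ be a finite path in $\cT$, and let $x,y \in \cH$ lie over its endpoints. Suppose that $\|P\|_w \leq 1$ for every vertex $w$ of $\tau$. Let $D \geq 0$ be an integer, and let $\omega$ be a bounded form whose residue vanishes on every edge with an endpoint within distance $D$ of $\tau$. Then
\begin{equation*}
\Bigl| \int_x^y P\omega \Bigr| \leq k\, |p|^{(D+1)k/2}\, \|\omega\| .
\end{equation*}
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:ML} to the $D$-neighborhood $S$ of $\tau$. Fix $e \in \partial S$, and let $w$ be the vertex of $\tau$ nearest to $e$. We may choose the coordinate $z$ adapted to $e$ so that $w$ corresponds to $p^{D+1}\Z_p$. Put $\rho = |p|^{D+1}$. All vertices of $\tau$ correspond to subdiscs of $p^{D+1}\Z_p$, so $|z(x)|$ and $|z(y)|$ are at most $\rho$.

Write $P = \sum_{i=0}^{k-2} b_i z^i\,dz^{1-k/2}$. The inequality $\|P\|_w \leq 1$ means that $|b_i| \rho^{i+1} \leq \rho^{k/2}$. Since $|1/m| \leq m$ for a positive integer $m$, the integral of $a_j b_i z^{i+j}\,dz$, for $j \geq 0$, has absolute value at most
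\begin{equation*}
\|\omega\|\, \rho^{k/2} \rho^{j} (j+k-1) \leq k \rho^{k/2} \|\omega\| .
\end{equation*}
We conclude by summing over $i$, $j$, and $e$.
\end{proof}

Let $\ell$ be a line in $\cT$, and choose a coordinate $z$ in which its ends are $0$ and $\infty$. We define
\begin{equation*}
\omega_\ell = (dz/z)^{k/2} \qquad \text{and} \qquad P_\ell = (dz/z)^{1-k/2} \in V .
\end{equation*}
These depend on $z$ only up to sign. Both have norm $1$ at each vertex of $\ell$, and $\|\omega_\ell\| = 1$. The cochain $\res \omega_\ell$ is supported on the edges of $\ell$ and has norm $1$.

\begin{lemma} \label{lem:lines}
There are an integer $d \geq 1$ and a real number $\theta > 0$, depending only on $p$ and $k$, with the following property. Let $\ell$ and $\ell'$ be lines at distance $d$, and let $w$ be the vertex of $\ell'$ nearest to $\ell$. Suppose that $x$ and $y$ lie over vertices of $\ell'$ that are on opposite sides of $w$, each at distance at least $d$ from $w$. Then
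\begin{equation*}
\Bigl| \int_x^y P_{\ell'}\, \omega_\ell \Bigr| = \theta .
\end{equation*}
\end{lemma}
\begin{proof}
Let $b$ be the nonzero rational number
\begin{equation*}
b = \int_0^1 \bigl( u(1-u) \bigr)^{k/2-1} du = \frac{(k/2-1)!^2}{(k-1)!},
\end{equation*}
and choose $d \geq 1$ with $k |p|^d < |b|$. Take a coordinate $u$ in which the ends of $\ell'$ are $0$ and $1$, with $x$ on the side of $0$, and one end of $\ell$ is $\infty$. This is a coordinate at $w$. The other end of $\ell$ is $-1/\epsilon$ with $|\epsilon| = |p|^d$, and both $|u(x)|$ and $|1-u(y)|$ are at most $|p|^d$. We have
\begin{equation*}
P_{\ell'}\,\omega_\ell = \pm \epsilon^{k/2} \bigl( u(1-u) \bigr)^{k/2-1} (1+\epsilon u)^{-k/2}\, du .
\end{equation*}
This is holomorphic on the disc $|u| < p$, so we may integrate it term by term.

Remove the factor $\pm\epsilon^{k/2}$ and expand in powers of $\epsilon$. The coefficient of $\epsilon^j$ is a polynomial in $u$ with integer coefficients and degree at most $j+k-2$. The coefficients of its primitive have absolute value at most $j+k-1$. Hence the terms with $j \geq 1$ contribute at most $k|p|^d$, and the contribution of $j = 0$ differs from $b$ by at most $k|p|^d$. The lemma holds with $\theta = |b|\,|p|^{dk/2}$.
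\end{proof}

\section{Monodromy and periods}
\label{sec:periods}

Let $\Gamma \subset \PGL_2(\Q_p)$ be a discrete, cocompact subgroup. It may have torsion, and it may invert edges. We write $G = \Gamma \backslash \cT$, and $n = n(\Gamma)$ for the number of orbits of vertices. The distance between two vertices of $G$ is the least distance between their lifts.

We call a vertex of $\cT$, or its image in $G$, \emph{$R$-good} if every $\gamma \neq 1$ in $\Gamma$ moves it by more than $2R$. The vertices within distance $R$ of such a vertex have trivial stabilizers and distinct images in $G$. Let $\varepsilon_R(\Gamma)$ be the proportion of the vertices of $G$ that are not $R$-good.

Let $S_k(\Gamma)$ be the space of $\Gamma$-invariant forms. These are bounded, because $G$ is finite. We will use the theorem of Manin--Drinfeld, Schneider, and Teitelbaum that the residue is an isomorphism \cite{MD,Schneider,Teitelbaum}:
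\begin{equation} \label{eqn:res}
\res : S_k(\Gamma) \xrightarrow{\ \sim\ } \{ \Gamma\text{-invariant harmonic cochains} \}.
\end{equation}
See also \cite[\S2]{DT}. The statement for general $\Gamma$ follows from the one for a torsion-free normal subgroup of finite index by taking invariants.

There are at most $(p+1)n$ orbits of oriented edges. When $k = 2$, an invariant cochain takes opposite scalar values on opposite orbits. Therefore
\begin{equation} \label{eqn:dim}
\dim S_k(\Gamma) \leq (k-1)(p+1)n \qquad \text{and} \qquad \dim S_2(\Gamma) \leq \tfrac12 (p+1) n .
\end{equation}

Let $\cH^\circ$ be the set of points of $\cH$ that lie over vertices. For $\omega \in S_k(\Gamma)$ and $x,y \in \cH^\circ$, we define two elements of $V^\vee$:
\begin{equation*}
I_\omega(x,y)(P) = \int_x^y P\omega, \qquad \qquad M_\omega(x,y) = \sum_e (\res\omega)(e).
\end{equation*}
The sum is taken over the oriented edges of the path from the vertex under $x$ to the vertex under $y$. The functions $\gamma \mapsto I_\omega(x,\gamma x)$ and $\gamma \mapsto M_\omega(x,\gamma x)$ are cocycles whose classes do not depend on $x$. They define the Coleman and Schneider maps
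\begin{equation*}
\col, \sch : S_k(\Gamma) \to H^1(\Gamma, V^\vee).
\end{equation*}
When $k=2$ and $\Gamma$ is torsion-free, these are the pairings $\log q$ and $\ord q$ of the introduction. For $c \in \Cp$, we set
\begin{equation*}
W_c = \ker(\col - c\,\sch) \subset S_k(\Gamma).
\end{equation*}
Our aim is to bound the codimension of $W_c$ from below.

\begin{lemma} \label{lem:primitive}
If $\omega \in W_c$ then there is a $\Gamma$-equivariant function $F : \cH^\circ \to V^\vee$ such that $I_\omega(x,y) = F(y) - F(x)$ whenever $\res\omega$ vanishes along the path between the vertices under $x$ and $y$.
\end{lemma}
\begin{proof}
Put $J = I_\omega - cM_\omega$ and fix $x_0 \in \cH^\circ$. By assumption, there is a $\xi \in V^\vee$ with $J(x_0,\gamma x_0) = \gamma\xi - \xi$ for all $\gamma$. Set $F(x) = \xi + J(x_0,x)$. Then $F(y) - F(x) = J(x,y)$ and
\begin{equation*}
F(\gamma x) = \xi + J(x_0,\gamma x_0) + \gamma J(x_0,x) = \gamma F(x). \qedhere
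\end{equation*}
\end{proof}

\section{The rank of the period map}
\label{sec:rank}

Fix positive integers $d$ and $L$. A \emph{passing pair} consists of two paths $\sigma$ and $\tau$ in $\cT$, each of length $2L$, that are at distance $d$ from one another and whose nearest points are their midpoints.

Lemma~\ref{lem:pairs}, in the appendix, supplies many passing pairs with few endpoints. More precisely, for any positive integers $d$, $D$, and $K$, it gives constants $L \geq \max(d,D)$, $R$, and $\eta > 0$ such that the following holds whenever $\varepsilon_R(\Gamma) \leq 1/2$. There are a set $H$ of vertices of $G$ and passing pairs $(\sigma_i,\tau_i)$, for $1 \leq i \leq m$, satisfying:
\begin{enumerate}[label=(\roman{*})]
\item \label{it:ends} the endpoints of every $\sigma_i$ and every $\tau_i$ lie over $H$;
\item \label{it:far} $\dist(\gamma\sigma_j,\tau_i) > D$ for $\gamma \in \Gamma$, unless $\gamma = 1$ and $i = j$;
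\item \label{it:many} $m \geq K\,\#H + \eta n$.
\end{enumerate}

\begin{theorem} \label{thm:rank}
There are constants $R$ and $\eta > 0$, depending only on $p$ and $k$, such that if $\varepsilon_R(\Gamma) \leq 1/2$ then $\codim W_c \geq \eta\, n(\Gamma)$ for every $c \in \Cp$.
\end{theorem}
\begin{proof}
Take $d$ and $\theta$ from Lemma~\ref{lem:lines}, choose $D \geq 1$ with $k|p|^{(D+1)k/2} < \theta$, and put $K = 2(k-1)$. Let $H$ and $(\sigma_i,\tau_i)$ be as above. Extend $\sigma_i$ and $\tau_i$ to lines $\ell_i$ and $\ell_i'$. These are still at distance $d$.

\textsc{Step 1.} The forms. Let $\alpha_i$ be the cochain that agrees with $\res\omega_{\ell_i}$ on the edges of $\sigma_i$ and vanishes elsewhere. It has norm at most $1$, and it is harmonic except at the endpoints of $\sigma_i$. For $a \in \Cp^m$, put $|a| = \max_i |a_i|$ and
\begin{equation*}
\alpha_a = \sum_{i=1}^m a_i \sum_{\gamma \in \Gamma} \gamma\alpha_i .
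\end{equation*}
The sum is locally finite and defines an invariant cochain with $\|\alpha_a\| \leq |a|$. By~\ref{it:ends}, it is harmonic at all vertices that do not lie over $H$. By invariance, harmonicity over one vertex of $H$ amounts to at most $k-1$ linear conditions on $a$. The subspace $U \subset \Cp^m$ on which $\alpha_a$ is harmonic therefore satisfies
\begin{equation} \label{eqn:U}
\dim U \geq m - (k-1)\,\#H .
\end{equation}
For $a \in U$, let $\omega_a \in S_k(\Gamma)$ correspond to $\alpha_a$ under~\eqref{eqn:res}. By Lemma~\ref{lem:norm}, $\|\omega_a\| \leq |a|$.

\textsc{Step 2.} Their integrals. Choose a point $\xi_h \in \cH^\circ$ over each $h \in H$. By~\ref{it:ends}, we can find points $x_i$ and $y_i$ over the two endpoints of $\tau_i$, each of which is a $\Gamma$-translate of some $\xi_h$. Define a linear map $\Phi : U \to \Cp^m$ by
\begin{equation*}
\Phi_i(a) = \int_{x_i}^{y_i} P_{\ell_i'}\, \omega_a .
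\end{equation*}
We claim that $\Phi$ is injective.

Consider the edges with an endpoint within distance $D$ of $\tau_i$. On these edges, $\alpha_a = a_i\alpha_i$ by~\ref{it:far}. We also have $\alpha_i = \res\omega_{\ell_i}$ there, because the edges of $\ell_i$ outside $\sigma_i$ are at distance at least $L+d > D$ from $\tau_i$. We may therefore apply Lemma~\ref{lem:decay} to the form $\omega_a - a_i\omega_{\ell_i}$, which has norm at most $|a|$. For $a \neq 0$, it gives
\begin{equation*}
\Bigl| \Phi_i(a) - a_i \int_{x_i}^{y_i} P_{\ell_i'}\,\omega_{\ell_i} \Bigr| < \theta\,|a| .
\end{equation*}
Since $L \geq d$, the integral in this formula has absolute value $\theta$, by Lemma~\ref{lem:lines}. Choosing $i$ with $|a_i| = |a|$, we find that $\Phi_i(a) \neq 0$. This proves the claim.

\textsc{Step 3.} The kernel. Let $U'$ be the subspace of those $a \in U$ for which $\omega_a \in W_c$. We saw in Step~2 that $\res\omega_a = a_i \res\omega_{\ell_i}$ along $\tau_i$, and this is zero because $\tau_i$ is disjoint from $\ell_i$. If $a \in U'$, Lemma~\ref{lem:primitive} therefore gives an equivariant function $F$ with
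\begin{equation*}
\Phi_i(a) = \bigl( F(y_i) - F(x_i) \bigr)(P_{\ell'_i}) \qquad \text{for all } i.
\end{equation*}
By equivariance, the right side is a linear function of $(F(\xi_h))_{h \in H}$, and this linear function does not depend on $a$. Thus $\Phi(U')$ lies in the image of a linear map $(V^\vee)^H \to \Cp^m$. As $\Phi$ is injective, $\dim U' \leq (k-1)\,\#H$.

The quotient $U/U'$ injects into $S_k(\Gamma)/W_c$. From~\eqref{eqn:U} and~\ref{it:many} we conclude that
\begin{equation*}
\codim W_c \geq m - 2(k-1)\,\#H \geq \eta n . \qedhere
\end{equation*}
\end{proof}

\section{The leading term in weight two}
\label{sec:two}

In this section, $k = 2$ and $p$ is odd. Then $V = \Cp$, forms are differentials, and cochains take scalar values. We will obtain a better bound by allowing the two subgraphs to fill almost all of $G$.

Each $1$-good vertex of $G$ has $p+1$ distinct neighbors, all different from itself. Let $A$ and $B$ be disjoint sets of $1$-good vertices. We use the same letters for the subgraphs that they span, which have no loops or multiple edges. Let $E$ be the set of edges oriented from $A$ to $B$. The group $\Gamma$ acts freely on the vertices over $A \cup B$, so we may make the choices below equivariantly and index them by vertices and edges of $G$.

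For each $e \in E$ choose an adapted coordinate $z_e$. Then $z_{\bar e} = p/z_e$ is adapted to $\bar e$. We regard a cycle $\alpha \in H_1(A,\Z)$ as an invariant harmonic cochain supported over $A$, and write $\omega_\alpha$ for the corresponding element of $S_2(\Gamma)$. For $v \in A$, let $\eta_{\alpha,v}$ be the differential on $\PP^1_v$ that has at most simple poles, at the points $t_{e'}$, with residues $\alpha(e')$ modulo $p$. We use the same notation for cycles $\beta$ on $B$.

If $e = (v,w) \in E$, then $\eta_{\alpha,v}$ is regular at $t_e$ and $\eta_{\beta,w}$ is regular at $t_{\bar e}$. We may therefore put
\begin{equation*}
\ev_e(\alpha) = \frac{\eta_{\alpha,v}}{dz_e}(t_e) \qquad \text{and} \qquad \ev_e(\beta) = \frac{\eta_{\beta,w}}{dz_{\bar e}}(t_{\bar e}).
\end{equation*}
These define linear maps $\ev_A : H_1(A,\F_p) \to \F_p^E$ and $\ev_B : H_1(B,\F_p) \to \F_p^E$.

Finally, choose points $x_w \in \cH_w$, equivariantly for the vertices $w$ over $B$. For $\alpha \in H_1(A,\Z)$ and $\beta \in H_1(B,\Z)$, the period of $\omega_\alpha$ along $\beta$ is
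\begin{equation} \label{eqn:period}
\langle \alpha,\beta \rangle = \sum_{(w,w')} \beta(w,w') \int_{x_w}^{x_{w'}} \omega_\alpha .
\end{equation}
Here $(w,w')$ runs over one oriented lift of each edge of $B$.

\begin{proposition} \label{prop:leading}
We have $|\langle\alpha,\beta\rangle| \leq |p|$, and the image of $p^{-1}\langle\alpha,\beta\rangle$ in the residue field of $\Cp$ is
\begin{equation*}
- \sum_{e \in E} \ev_e(\alpha) \ev_e(\beta).
\end{equation*}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:norm}, $\|\omega_\alpha\| \leq 1$. By~\eqref{eqn:cauchy}, the reduction of $\omega_\alpha$ at any vertex $v$ has at most simple poles, and its residues are given by $\alpha$. It is therefore $\eta_{\alpha,v}$ if $v$ lies over $A$, and zero otherwise.

Let $e' = (w,w')$ be an edge over $B$, and apply Lemma~\ref{lem:ML} to the subtree $S$ consisting of this edge. The lemma applies because $\alpha$ vanishes on all edges with an endpoint over $B$. For $e \in \partial S$, write $\omega_e = \sum_{j \geq 0} a_j z_e^j\,dz_e$, where we choose any adapted coordinate if $e$ does not lie over $E$. We have $|a_j| \leq 1$, and $|z_e| \leq |p|$ at both $x_w$ and $x_{w'}$. Since $p$ is odd, $|p^{j+1}/(j+1)| \leq |p|^2$ for $j \geq 1$. Putting $y_e = z_e/p$, we obtain
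\begin{equation} \label{eqn:one-edge}
\frac1p \int_{x_w}^{x_{w'}} \omega_e \equiv a_0 \bigl( y_e(x_{w'}) - y_e(x_w) \bigr) \pmod p .
\end{equation}
The reduction of $a_0$ is $\ev_e(\alpha)$ if $e$ lies over $E$, and zero otherwise.

If $e$ ends at $w$, then $y_e$ is a coordinate at $w$. Its reduction $\bar y_e$ is a function on $\PP^1_w$ with a simple pole at $t_{\bar e}$. The difference in~\eqref{eqn:one-edge} reduces to $\bar y_e(t_{e'}) - \bar y_e(\bar x_w)$. If $e$ ends at $w'$, we get the negative of the analogous expression for $w'$ and $\bar e'$. Since $\beta(\bar e') = -\beta(e')$, it follows that $p^{-1}\langle\alpha,\beta\rangle$ reduces to
\begin{equation*}
\sum_{e = (v,w) \in E} \ev_e(\alpha) \sum_{e'} \beta(e') \bigl( \bar y_e(t_{e'}) - \bar y_e(\bar x_w) \bigr),
\end{equation*}
where $e'$ runs over the edges leaving $w$, other than $\bar e$. The terms involving $\bar x_w$ cancel because $\beta$ is harmonic. The remaining terms of the inner sum are the residues of $\bar y_e\,\eta_{\beta,w}$ away from $t_{\bar e}$. As $y_e = 1/z_{\bar e}$, the residue at $t_{\bar e}$ is $\ev_e(\beta)$. The proposition follows from the residue theorem.
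\end{proof}

For $v \in A \cup B$, let $i_v$ be the number of neighbors of $v$ in the same set as $v$, and let $o_v$ be the number in the other set. Put $s_v = i_v - o_v$.

\begin{lemma} \label{lem:kernel}
We have
\begin{equation*}
\dim \ker \ev_A \leq \sum_{v \in A} \frac{s_v^2}{i_v+o_v+2},
\end{equation*}
and likewise for $B$.
\end{lemma}
\begin{proof}
Choose a total order on $A$, and let $j_v$ be the number of neighbors of $v$ in $A$ that precede it. Suppose that $\alpha \in \ker\ev_A$ and that $\eta_{\alpha,u} = 0$ for all $u < v$. Then $\eta_{\alpha,v}$ can have poles only at the $i_v - j_v$ points corresponding to later neighbors, and it vanishes at $o_v$ other specified points. It is thus a section of a fixed line bundle of degree $s_v - j_v - 2$ on $\PP^1_v$. Filtering the kernel by these conditions gives
\begin{equation*}
\dim\ker\ev_A \leq \sum_{v \in A} \max(0,\ s_v - j_v - 1).
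\end{equation*}
Now average over all orders. The number $j_v$ is uniformly distributed on $\{0,\ldots,i_v\}$. The average of the term indexed by $v$ is zero if $s_v \leq 0$, and is $s_v(s_v-1)/(2i_v+2)$ otherwise. In the latter case, $2i_v + 2 \geq i_v+o_v+2$.
\end{proof}

\begin{corollary} \label{cor:cut}
For every $c \in \Cp$,
\begin{equation} \label{eqn:cut}
\codim W_c \geq \sum_{v \in A \cup B} \Bigl( \frac{s_v}{2} - 1 - \frac{s_v^2}{i_v+o_v+2} \Bigr).
\end{equation}
\end{corollary}
\begin{proof}
Extend~\eqref{eqn:period} linearly to $\alpha \in H_1(A,\Cp)$. The residue of $\omega_\alpha$ vanishes over $B$. If $\omega_\alpha \in W_c$, the integrals in~\eqref{eqn:period} are therefore differences of values of an invariant function, by Lemma~\ref{lem:primitive}, and $\langle\alpha,\beta\rangle = 0$ for every cycle $\beta$. Hence $\codim W_c$ is at least the rank of the pairing~\eqref{eqn:period}.

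The rank of a matrix cannot increase on reduction. By Proposition~\ref{prop:leading}, the rank of~\eqref{eqn:period} is thus at least that of the standard pairing between the images of $\ev_A$ and $\ev_B$ in $\F_p^E$. This is at least
\begin{equation*}
\dim H_1(A,\F_p) + \dim H_1(B,\F_p) - \#E - \dim\ker\ev_A - \dim\ker\ev_B .
\end{equation*}
The first two terms sum to at least $\sum_v (i_v/2 - 1)$, and $\#E = \sum_v o_v/2$. We conclude by Lemma~\ref{lem:kernel}.
\end{proof}

Lemma~\ref{lem:partition} provides a choice of $A$ and $B$ for which the right side of~\eqref{eqn:cut} is large. We obtain the following theorem:

\begin{theorem} \label{thm:two}
Let $p$ be odd and let $k = 2$. There are constants $R$ and $C$, depending only on $p$, such that for all $\Gamma$ and all $c \in \Cp$,
\begin{equation*}
\codim W_c \geq \Bigl( \frac{2}{\pi}\sqrt p - 5 - C\varepsilon_R(\Gamma) \Bigr)\, n(\Gamma).
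\end{equation*}
\end{theorem}

\section{Newforms}
\label{sec:newforms}

Let $N > 1$ be squarefree and prime to $p$, with $\nu(N)$ prime factors. We write $N = N^-N^+$, where $N^+ = 1$ if $\nu(N)$ is odd and $N^+$ is the largest prime factor of $N$ otherwise. Let $\cO$ be an Eichler order of level $N^+$ in the definite quaternion algebra over $\Q$ of discriminant $N^-$. Fix an isomorphism $\cO \otimes \Z_p \simeq \mathrm M_2(\Z_p)$. The image $\Gamma_N$ of $\cO[1/p]^\times$ in $\PGL_2(\Q_p)$ is discrete and cocompact.

We recall two results about this group. First, the Jacquet--Langlands correspondence and~\eqref{eqn:res} identify $S_k(\Gamma_N)$, as a module over the Hecke algebra away from $pN$, with the space of cusp forms of weight $k$ on $\Gamma_0(pN)$ that are new at the primes dividing $pN^-$ and on which $U_p$ acts by $p^{k/2-1}$ (see \cite{Teitelbaum,BDIS}). Thus
\begin{equation} \label{eqn:JL}
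S_k(\Gamma_N) = S^{\rm old} \oplus \bigoplus_{f \in \cF_k(p,N)} \Cp\,\omega_f ,
\end{equation}
where $S^{\rm old} = 0$ if $N^+ = 1$, and $S^{\rm old} \simeq S_k(\Gamma_{N^-})^{\oplus 2}$ otherwise.

Second, for $f \in \cF_k(p,N)$ we have
\begin{equation} \label{eqn:teitelbaum}
\col(\omega_f) = \cL_f \cdot \sch(\omega_f).
\end{equation}
This relation is Teitelbaum's definition of the $\cL$-invariant \cite{Teitelbaum}. In weight two it agrees with the definition of \cite{MTT}, by the $p$-adic uniformization of the Jacobian of the Shimura curve. In higher weight it agrees with that of Fontaine and Mazur, by a theorem of Iovita and Spie\ss\ \cite{IS}.

By strong approximation, the vertices of $\Gamma_N \backslash \cT$ correspond to the right ideal classes of $\cO$. The left order $\cO_v$ attached to a vertex $v$ of $\cT$ agrees with $\cO$ away from $p$, and at $p$ it is the endomorphism ring of a lattice representing $v$. The groups $\cO_v^\times/\{\pm1\}$ have order at most $12$. Eichler's mass formula \cite[Chapter~25]{Voight} therefore gives
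\begin{equation} \label{eqn:mass}
\frac{\mu(N)}{12} \leq n(\Gamma_N) \leq \mu(N), \qquad \text{where} \quad \mu(N) = \prod_{l \mid N^-}(l-1) \prod_{l \mid N^+}(l+1).
\end{equation}

\begin{lemma} \label{lem:converge}
As $N \to \infty$, we have $\dim S^{\rm old} = o(n(\Gamma_N))$, and $\varepsilon_R(\Gamma_N) \to 0$ for each $R$.
\end{lemma}
\begin{proof}
If $N^+ > 1$, then~\eqref{eqn:dim} and~\eqref{eqn:mass} give
\begin{equation*}
\dim S^{\rm old} \leq \frac{24(k-1)(p+1)}{N^+ + 1}\, n(\Gamma_N).
\end{equation*}
The largest prime factor of a squarefree integer tends to infinity with that integer. This proves the first assertion.

Suppose that some $\gamma \neq 1$ in $\Gamma_N$ moves $v$ by a distance $j \leq 2R$. After multiplying by a power of $p$, we can represent $\gamma$ by an element $b \in \cO_v - p\cO_v$. Then $b$ has reduced norm $p^j$ and does not lie in $\Q$. Hence $\Q(b) \cap \cO_v$ is an imaginary quadratic order that is optimally embedded in $\cO_v$, and its discriminant lies between $-4p^{2R}$ and $0$.

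There are finitely many such quadratic orders $\mathfrak o$, independently of $N$. By Eichler's embedding formula \cite[Chapter~30]{Voight}, the number of optimal embeddings of $\mathfrak o$ in $\cO_v$, taken up to conjugation by units and summed over the ideal classes, is the class number of $\mathfrak o$ times a product of local factors. For squarefree $N$, these factors are at most $2$ at the primes dividing $N$ and are $1$ elsewhere. The number of vertices that are not $R$-good is therefore at most $2^{\nu(N)}$ times a constant depending on $p$ and $R$. Since $2^{\nu(N)}/\mu(N) \to 0$, the second assertion follows from~\eqref{eqn:mass}.
\end{proof}

\begin{theorem} \label{thm:main}
For every prime $p$ and every even $k \geq 2$, the proportion $\delta(p,k)$ defined in~\eqref{eqn:delta} is positive. In particular, $\cL_f \neq 0$ for a proportion of the forms $f \in \cF_k(p,N)$ that is bounded away from zero for all sufficiently large squarefree $N$ prime to $p$. Moreover,
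\begin{equation*}
\delta(p,2) \geq \frac{\frac{4}{\pi}\sqrt p - 10}{p+1},
\end{equation*}
and there is an absolute constant $\delta_0 > 0$ such that $\delta(p,2) \geq \delta_0\,p^{-1/2}$ for all $p$.
\end{theorem}
\begin{proof}
By~\eqref{eqn:teitelbaum}, the forms $\omega_f$ with $\cL_f = c$ are linearly independent elements of $W_c$. By~\eqref{eqn:JL} and Lemma~\ref{lem:converge}, we have
\begin{equation*}
\#\{ f \in \cF_k(p,N) : \cL_f \neq c \} \geq \codim W_c - \dim S^{\rm old} = \codim W_c - o(n(\Gamma_N)),
\end{equation*}
uniformly in $c$. On the other hand, $\#\cF_k(p,N) \leq \dim S_k(\Gamma_N)$, which is bounded by~\eqref{eqn:dim}.

By Lemma~\ref{lem:converge}, Theorem~\ref{thm:rank} applies to $\Gamma_N$ for all large $N$. It gives
\begin{equation*}
\delta(p,k) \geq \frac{\eta}{(k-1)(p+1)} > 0 .
\end{equation*}
The explicit bound for $\delta(p,2)$ is negative if $p \leq 61$. For $p \geq 67$ it follows in the same way from Theorem~\ref{thm:two}. For these primes it exceeds a fixed positive multiple of $p^{-1/2}$. The finitely many remaining values of $\delta(p,2)$ are positive, and this proves the last assertion.
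\end{proof}

\begin{remark}
Let $a_p(\kappa)$ be the eigenvalue of $U_p$ in weight $\kappa$ on the $p$-adic family through $f$. One has $\cL_f = -2a_p'(k)/a_p(k)$ \cite{GS,Colmez10}. Theorem~\ref{thm:main} therefore shows that, for a positive proportion of $f \in \cF_k(p,N)$, this eigenvalue has nonzero derivative at $f$.
\end{remark}

\appendix
\section{Random subgraphs}
\label{sec:random}

We keep the notation of Section~\ref{sec:periods}. This appendix uses only the action of $\Gamma$ on the $(p+1)$-regular tree $\cT$. We write $b(r)$ for the number of vertices in a ball of radius $r$ in $\cT$.

\begin{lemma} \label{lem:pairs}
Given positive integers $d$, $D$, and $K$, there are constants $L \geq \max(d,D)$, $R$, and $\eta > 0$, depending only on these integers and on $p$, with the following property. If $\varepsilon_R(\Gamma) \leq 1/2$, then there are a set $H$ of vertices of $G$ and passing pairs $(\sigma_i,\tau_i)$ that satisfy conditions \ref{it:ends}, \ref{it:far}, and~\ref{it:many} of Section~\ref{sec:rank}.
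\end{lemma}
\begin{proof}
We will choose $L$ at the end of the proof. Put $R = L+d+D$.

For each $R$-good vertex $v$ of $G$, fix a lift $\tilde v$ and a vertex $\tilde v'$ at distance $d$ from it. Fix two edges leaving $\tilde v$ and two edges leaving $\tilde v'$, none of them on the path between these vertices. This is possible because $p+1 \geq 3$. Each of the four edges begins $p^{L-1}$ paths of length $L$, which we call \emph{legs}. For fixed $v$, the final vertices of all the legs have distinct images in $G$.

Let $H'$ and $H''$ be independent random sets of vertices of $G$, each containing every vertex independently with probability $p^{1-L}$. Put $H = H' \cup H''$. For each of the two edges at $\tilde v$, choose uniformly at random a leg that begins with that edge and ends over $H'$, if there is one. Do the same at $\tilde v'$, using $H''$. All of these choices use independent randomness.

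Let $\sigma_v$ be the union of the legs chosen at $\tilde v$, and $\tau_v$ the union of those chosen at $\tilde v'$. The family $(\sigma_v)$ is independent of the family $(\tau_v)$. We call $v$ \emph{complete} if all four legs exist. In that case $(\sigma_v,\tau_v)$ is a passing pair with endpoints over $H$. The four legs exist independently, each with probability at least $1-\exp(-1) > 1/2$. At least half of the vertices are $R$-good, so the expected number of complete vertices is at least $n/32$.

We next estimate how often the paths come close to each other. By symmetry, any given leg is chosen with probability at most $p^{1-L}$. A vertex of $\cT$ at distance $j$ from $\tilde v$, with $1 \leq j \leq L$, therefore lies on $\sigma_v$ with probability at most $p^{1-j}$. Fix a vertex $x$ of $G$. It has at most one lift within distance $L$ of $\tilde v$, and this lift is at distance $j$ for at most $(p+1)p^{j-1}$ vertices $v$. Hence
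\begin{equation*}
\sum_v \Pr(x \text{ lies under } \sigma_v) \leq 1 + (p+1)L \leq (p+2)L .
\end{equation*}
Each vertex of $G$ lies under $\tilde v'$ for at most $b(d)$ vertices $v$, so the corresponding sum for the $\tau_v$ is at most $b(d)(p+2)L$.

Call an ordered pair $(u,v)$ of distinct $R$-good vertices a \emph{conflict} if the images of $\sigma_u$ and $\tau_v$ in $G$ are within distance $D$. There are at most $b(D)\,n$ ordered pairs of vertices of $G$ within distance $D$ of each other. By the independence of the two families, the expected number of conflicts is at most $C L^2 n$, where $C = b(D)\,b(d)(p+2)^2$.

Now retain each $R$-good vertex independently with probability $t = 1/(64\,C L^2)$. Discard the vertices that are not complete, and discard one member of each conflict whose two members were both retained. If $m$ vertices remain, then
\begin{equation*}
\EE\, m \geq \frac{tn}{32} - t^2 C L^2 n = \frac{tn}{64} \qquad \text{and} \qquad \EE\,\#H \leq 2p^{1-L} n .
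\end{equation*}
Choose $L \geq \max(d,D)$ so large that $2Kp^{1-L} \leq t/128$, and put $\eta = t/128$. Then $\EE(m - K\,\#H) \geq \eta n$, so some outcome satisfies~\ref{it:many}.

The remaining pairs satisfy~\ref{it:ends}, and they satisfy~\ref{it:far} for $i \neq j$ because there are no conflicts among them. Finally, if $\gamma \neq 1$ and $v$ is $R$-good, then
\begin{equation*}
\dist(\gamma\sigma_v,\tau_v) \geq \dist(\gamma\tilde v,\tilde v) - 2L - d > 2R - 2L - d \geq D .
\end{equation*}
This is~\ref{it:far} for $i = j$.
\end{proof}

\begin{lemma} \label{lem:partition}
There are constants $R$ and $C$, depending only on $p$, such that the $1$-good vertices of $G$ can be divided into two sets $A$ and $B$ for which the right side of~\eqref{eqn:cut} is at least
\begin{equation*}
\Bigl( \frac{2}{\pi}\sqrt p - 5 - C\varepsilon_R(\Gamma) \Bigr)\, n .
\end{equation*}
\end{lemma}
\begin{proof}
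Let $T$ be the adjacency operator on the real, square-summable functions on the vertices of $\cT$. Its norm is $2\sqrt p$ \cite{Kesten}. Fix an integer $r \geq 1$. For a vertex $v$ of $\cT$, let $\varphi_v$ be the unit vector whose value at $u$ is a positive constant times $p^{-\dist(u,v)/2}$ if $\dist(u,v) \leq r$, and is zero otherwise. Then $T\varphi_v$ is the sum of the $\varphi_w$ over the neighbors $w$ of $v$. A direct calculation gives
\begin{equation*}
\lambda := ( T\varphi_v,\varphi_v ) = \frac{2r(p+1)p^{-1/2}}{1 + r(p+1)p^{-1}} ,
\end{equation*}
which tends to $2\sqrt p$ as $r \to \infty$. Choose $r$ so that $(2\sqrt p - \lambda)/\pi \leq 12/(p+3)$, and put $R = r+2$.

Attach independent standard Gaussian variables to the vertices of $G$, and let $g_u$ be the variable attached to the image of $u \in \cT$. The sum $X_v = \sum_u \varphi_v(u) g_u$ depends only on the image of $v$ in $G$. Let $A$ consist of the $1$-good vertices with $X_v > 0$, and let $B$ consist of the other $1$-good vertices.

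Suppose that $v$ is $R$-good. Its neighbors are then $1$-good, so that
\begin{equation*}
i_v + o_v = p+1 \qquad \text{and} \qquad s_v = \operatorname{sgn}(X_v) \sum_{w} \operatorname{sgn}(X_w),
\end{equation*}
where $w$ runs over the neighbors of $v$. The ball of radius $r+1$ about $v$ injects into $G$. Hence $X_v$ and the $X_w$ are jointly Gaussian, each of variance $1$, and their correlations are the inner products of the corresponding vectors $\varphi$. These correlations are nonnegative.

For two such variables with correlation $\rho \in [0,1]$, the expected product of the signs is $\frac2\pi \arcsin\rho$. This lies between $\frac2\pi \rho$ and $\rho$. Therefore
\begin{equation*}
\EE\, s_v \geq \frac{2\lambda}{\pi} \qquad \text{and} \qquad \EE\, s_v^2 \leq \sum_{w,w'} (\varphi_w,\varphi_{w'}) = (T\varphi_v,T\varphi_v) \leq 4p .
\end{equation*}
The expected value of the term indexed by $v$ in~\eqref{eqn:cut} is thus at least
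\begin{equation*}
\frac{\lambda}{\pi} - 1 - \frac{4p}{p+3} = \frac{\lambda}{\pi} - 5 + \frac{12}{p+3} \geq \frac{2}{\pi}\sqrt p - 5 .
\end{equation*}
Only $\varepsilon_R(\Gamma)\,n$ vertices fail to be $R$-good, and every term of~\eqref{eqn:cut} is bounded in terms of $p$. The expected value of the whole sum therefore satisfies the required inequality for a suitable $C$, and so does its value for some outcome.
\end{proof}

\end{document}
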